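# The oracle complexity of Goldstein stationarity as a function of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many exact oracle calls a randomized algorithm needs to find a $(\delta,\epsilon)$-Goldstein stationary point of a Lipschitz function on $\mathbb R^d$. Up to logarithmic factors, the first-order complexity is $\delta^{-1}\epsilon^{-3}$ for $d\ge\epsilon^{-2}$, it is $\sqrt d\,\delta^{-1}\epsilon^{-2}$ for $\epsilon^{-2/3}\le d\le\epsilon^{-2}$, and it is $\delta^{-1}\epsilon^{-1}$ in polylogarithmic dimension. With function values alone, $\tilde O(d^3\delta^{-1}\epsilon^{-1})$ queries always suffice, and the complexity is $d\,\delta^{-1}\epsilon^{-3}$ for $d\ge\epsilon^{-2}$. Our construction also shows that gradient descent is nearly optimal for smooth nonconvex functions already in dimension $O(\log^2(1/\epsilon))$.

## 1. Introduction

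Gradient sampling [1] minimizes a nonsmooth nonconvex function by combining gradients sampled near the current iterate. Curtis and Li [2] reduce the cost of its iterations while keeping its asymptotic guarantees. We address the quantitative question behind this line of work: how many samples does any method need?

Let $f:\mathbb R^d\to\mathbb R$ be $L$-Lipschitz with $f(0)-\inf f\le\Delta$. With $\partial f$ the Clarke subdifferential, put
$$\partial_\delta f(x)=\operatorname{conv}\bigcup_{|y-x|\le\delta}\partial f(y).$$
The point $x$ is *$(\delta,\epsilon)$-stationary* if $\operatorname{dist}(0,\partial_\delta f(x))\le\epsilon$.

A value oracle returns $f(x)$. A first-order oracle also returns $\nabla f(x)$ when it exists. Let $Q_0$ and $Q_1$ be the least numbers of calls to these oracles with which a randomized algorithm outputs a $(\delta,\epsilon)$-stationary point of every such $f$ with probability at least $2/3$. Write
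$$N=\frac{\Delta}{\delta\epsilon}\ge1,\qquad \kappa=\frac L\epsilon\ge1,\qquad \ell=\log(3d\kappa N).$$
Tildes hide powers of $\ell$, and $C$ denotes sufficiently large absolute constants.

### Previous results

* The dimension-free bound $Q_1=\tilde O(N\kappa^2)$ is due to Zhang et al. [3]; see [4, 5] for the standard oracle. Davis et al. [4] used cutting planes to prove $Q_1=\tilde O(Nd\kappa)$. They obtained logarithmic dependence on $\kappa$ only for weakly convex functions.
* Kornowski and Shamir [6] proved $Q_0=O(Nd\kappa^2)$.
* Kornowski [7] proved a first-order lower bound $\Omega(N\kappa^2)$. It applies to zero-respecting algorithms, in dimension $\Theta(N\kappa^2)$, when $N=O(\kappa^2)$.
* Xia and Yuan [8] proved $Q_0=\Omega(d\min\{N,\kappa^2\})$ in large dimension. They list as open problems the exact-value complexity, the removal of such restrictions on $N$, and whether linear dependence on $\Delta$ is optimal above some dimension threshold.
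* Deterministic algorithms need a number of queries exponential in $d$ [9].

### New results

**Theorem 1.** For all parameters,
$$Q_1=O(N\sqrt d\,\kappa\,\ell^2),\qquad Q_1\le Q_0=O(Nd^3\ell^6).$$

**Theorem 2.** If $d\ge C\ell^3$, $\kappa\ge C\ell$ and $N\ge C$, then
$$Q_1=\tilde\Omega\big(N\min\{d^2,\ \sqrt d\,\kappa,\ \kappa^2\}\big),\qquad Q_0=\tilde\Omega\big(Nd\min\{d,\kappa^2\}\big).$$

Under these hypotheses, the two theorems and the known upper bounds give the following.

| Oracle | Dimension | Complexity |
|---|---|---|
| first-order | $d\ge\kappa^2$ | $\tilde\Theta(\Delta L^2/(\delta\epsilon^3))$ |
| first-order | $\kappa^{2/3}\le d\le\kappa^2$ | $\tilde\Theta(\sqrt d\,\Delta L/(\delta\epsilon^2))$ |
| either | $d=\ell^{O(1)}$ | $\tilde\Theta(\Delta/(\delta\epsilon))$ |
| value | $d\ge\kappa^2$ | $\tilde\Theta(d\,\Delta L^2/(\delta\epsilon^3))$ |

In the remaining ranges our bounds differ by a factor of at most $\tilde O(d)$, and we leave that gap open. We count only oracle calls; the algorithms use exact centroids.

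For smooth functions, the optimality of gradient descent is known in dimension polynomial in $1/\epsilon$ [10], while faster methods exist in very low dimension [11]. The next theorem rules out any bound of the form $\operatorname{poly}(d)\,\epsilon^{-2+a}$ with $a>0$.

**Theorem 3.** Consider functions with $H$-Lipschitz gradient and $f(0)-\inf f\le\Delta$. Let $N'=\Delta H/\epsilon^2\ge C$ and $d\ge C\log^2N'$. A randomized first-order algorithm needs $\Omega(N'/\log^3N')$ queries to find $x$ with $|\nabla f(x)|\le\epsilon$ with probability $2/3$.

### Standard facts

* **(F1)** A closed halfspace containing the centroid of a log-concave probability measure has mass at least $1/e$. If a convex body has identity covariance, a halfspace within distance $t$ of its centroid contains at least a fraction $1/e-t$ of its volume [12].
* **(F2)** A convex body with identity covariance lies within distance $d+1$ of its centroid [13].
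* **(F3)** Under $\mathcal N(0,s^2I)$ conditioned on a convex set, a unit linear functional has variance at most $s^2$ [14]. Applying this to exponential tilts shows that it exceeds its mean by $a$ with probability at most $e^{-a^2/2s^2}$.
* **(F4)** Conditioning a standard Gaussian vector on an event of probability $w$ moves its mean by at most $\sqrt{2\log(1/w)}$. This follows from Jensen's inequality.

## 2. Proof of Theorem 1

It suffices to give a routine with a fixed query budget that, at any nonstationary $x$, finds $y$ with $f(y)\le f(x)-\delta\epsilon/8$ with probability at least $1/2$. Run it up to $\lceil\log_2(30N)\rceil$ times at each iterate, move when it succeeds, and output the iterate if every run fails. There are at most $9N$ iterates, so the output is stationary with probability at least $2/3$.

Normalize so that $x=0$, $f(0)=0$, $\delta=\epsilon=1$ and $L=\kappa$. Let $\mathcal G=\partial_1f(0)$. Since $0$ is nonstationary, some unit vector $u$ satisfies $\langle g,u\rangle\le-1$ on $\mathcal G$. Put
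$$W=\operatorname{conv}\{u/2\pm e_i/(4\kappa):i\le d\}\subset K_0=B(0,3/4).$$
Then
$$\langle g,w\rangle\le-\tfrac14\quad(g\in\mathcal G,\ w\in W),\qquad \frac{\operatorname{vol}W}{\operatorname{vol}K_0}\ge(3\kappa\sqrt d)^{-d}\ge e^{-d\ell}.\tag{1}$$
As in [4], both routines shrink a convex set $K\supset W$, starting from $K_0$. Each round picks a center $v\in K$ and stops if $f(v)\le-1/8$. Below we assume $f(v)>-1/8$.

### 2.1 The first-order routine

Let $\pi=\mathcal N(0,I/d)$, and let $v$ be the centroid of $\pi$ conditioned on $K$. Draw $s$ uniformly from $[0,1]$ and $\zeta$ uniformly from $B(0,1/(32\kappa))$. Query $g=\nabla f(sv+\zeta)$, and intersect $K$ with $\{w:\langle g,w\rangle\le-1/4\}$. By (1), this keeps $W$.

By Fubini's theorem,
$$\mathbb E\langle g,v\rangle=\mathbb E[f(v+\zeta)-f(\zeta)]\ge-3/16.$$
Hence the depth $a=(\langle g,v\rangle+1/4)_+/\kappa$ has mean at least $1/(16\kappa)$.

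If $a>0$, the retained halfspace is at distance at least $a$ from $v$. By (F1) and (F3), $\log\pi(K)$ then decreases by at least
$$\max\{0.45,\ da^2/2\}\ge0.45\sqrt d\,a.$$
By (1), the total decrease is at most $d\ell+d/2\le2d\ell$. The expected number of unsuccessful rounds is therefore at most $72\sqrt d\,\kappa\ell$. Markov's inequality gives the first bound of Theorem 1.

### 2.2 The value-only routine

The idea is to smooth the indicator of a level set at a random scale. Its gradient gives a valid cut, and it can be estimated at a cost only polylogarithmic in $\kappa$.

For the analysis, replace $f$ by
$$y\mapsto\min_{|y'|\le1}\Big[f(y')+\max_{g\in\mathcal G}\langle g,y-y'\rangle\Big].$$
By the mean value theorem, this agrees with $f$ on the unit ball. It satisfies $f(y+e)-f(y)\le\max_{g\in\mathcal G}\langle g,e\rangle$ everywhere. We check at the end that, with high probability, no query leaves the unit ball.

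Let $v$ and $A^2$ be the centroid and covariance of the uniform measure on $K$, with $A\succ0$. On $\mathbb R\times\mathbb R^d$ define
$$\Phi(t,\xi)=f(tv+A\xi)+t/4,\qquad h=\mathbf 1\{\Phi>1/16\},\qquad h_r(p)=\mathbb E\,h(p+rZ),$$
where $Z$ is standard Gaussian. Then $r\nabla h_r(p)=\mathbb E[h(p+rZ)Z]$ has norm at most $1$.

For $w\in W$ put $\omega(w)=(1,A^{-1}(w-v))$. By (F2), $|\omega(w)|\le d+2$. The function $\Phi$ is $2\kappa$-Lipschitz and nonincreasing along each $\omega(w)$. It decreases at rate at least $1/4$ along $\omega^*=\omega(u/2)$, so it is nonincreasing along every vector within $1/(8\kappa)$ of $\omega^*$. Monotonicity passes to $h_r$, which gives
$$\langle\nabla h_r,\omega(w)\rangle\le0\quad(w\in W),\qquad|\nabla h_r|\le-8\kappa\langle\nabla h_r,\omega^*\rangle.\tag{2}$$

Set
$$\sigma=1/\lceil Cd\kappa\ell\rceil,\qquad D=8\kappa(d+2),\qquad\theta=\frac1{16\log(32D)},\qquad\beta=\frac\theta{200}.$$
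Since $\Phi(0,0)=0$ and $\Phi(1,0)>1/8$, we have $h_\sigma(0,0)\le1/4$ and $h_\sigma(1,0)\ge3/4$. A round has three steps.

1. Bisect on the grid $(\sigma/8)\mathbb Z\cap[0,1]$, estimating $h_\sigma(t,0)$ by sampling to within $\theta/400$. Find $t$ whose estimate is below $1/2$ while the estimate at $t+\sigma/8$ is at least $1/2$. Let $p=(t',0)$ with $t'$ uniform in $[t,t+\sigma/8]$.
2. Draw $r\in[\sigma/(32D),\sigma]$ with density proportional to $1/r$. Put $p'=p+\sqrt{\sigma^2-r^2}\,Z$, and let $g=r\nabla h_r(p')=(g_0,g_\perp)\in\mathbb R\times\mathbb R^d$.
3. Let $\hat g$ be the average of $Cd^2\ell^3$ fresh samples $h(p'+rZ)Z$. Intersect $K$ with $\{w:\langle\hat g,\omega(w)\rangle\le\beta\}$.

Call the round *accurate* if the estimates in step 1 have the stated precision, $|\hat g-g|\le\beta$, and $|\langle\hat g-g,\omega(w)\rangle|\le\beta$ at the $2d$ vertices of $W$. By subgaussian concentration, a round of $O(d^2\ell^3)$ queries is accurate with probability at least $1-e^{-C\ell}$. By (2), an accurate round keeps $W$.

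**Lemma 4.** Let $X=g_0+|g_\perp|/10$. If the estimates in step 1 have the stated precision, then $\Pr(X\ge\theta/48)\ge\theta/96$.

*Proof.* Since $h_\sigma$ is $1/\sigma$-Lipschitz, $h_\sigma(p)\in[1/4,3/4]$. The Itô isometry gives
$$\frac3{16}\le\operatorname{Var}h(p+\sigma Z)=\int_0^\sigma2r\,\mathbb E\big|\nabla h_r\big(p+\sqrt{\sigma^2-r^2}\,Z\big)\big|^2dr.$$
For each $r$, the gradient in the integrand has mean $\nabla h_\sigma(p)$. By (2), its expected norm is at most $D/\sigma$. Its norm is also at most $1/r$. So the range $r\le\sigma/(32D)$ contributes at most $1/16$, and consequently
$$\mathbb E|g|\ge\mathbb E|g|^2\ge\theta.$$
By the choice of $t$,
$$\mathbb Eg_0=\frac{8\,\mathbb Er}{\sigma}\big[h_\sigma(t+\sigma/8,0)-h_\sigma(t,0)\big]\ge-\frac\theta{25}.$$
Pointwise, $|g|\le|g_0|+|g_\perp|\le12X_+-11g_0$. Hence $\mathbb EX_+\ge\theta/24$. The claim follows because $X\le2$. ∎

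In an accurate round with $X\ge\theta/48$, we have $\hat g_0+|\hat g_\perp|/10>\beta$. By (F1), the cut then removes at least a quarter of the volume of $K$. By (1), this can happen at most $4d\ell$ times while $W\subset K$. So the routine stops within $Cd\ell^2$ rounds with probability at least $3/4$, after $O(d^3\ell^5)$ queries.

Every point at which $\Phi$ is sampled has the form $(t,0)+\sigma Z$ with $t\in[0,1]$ and $Z$ standard Gaussian. The corresponding argument of $f$ has norm at most $3/4+2\sigma|Z|$. Thus all queries lie in the unit ball with probability at least $0.99$. Theorem 1 follows. ∎

## 3. A long chain in small dimension

The lower bound has three parts:

* a *clock*, which forces about $N$ sequential stages while keeping the Lipschitz constant bounded (this section);
* a *lock* at each stage, with all locks sharing one block of variables (Sections 4 and 5);
* a transformation that makes most gradient queries uninformative (Section 6).

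Chains of hidden random directions are standard [10], and attaching an inner problem to each stage appears in [7, 8]. Maxima of linear forms were used for exact-value convex lower bounds in [15].

The functions in Sections 3–5 are semialgebraic. They are $C^1$ near almost every point, and almost everywhere their gradient equals that of any active branch of the defining maxima and minima. Write $[a]_0^b=\min\{b,\max\{0,a\}\}$.

### The clock

Fix $J\ge5$ and put
$$\eta=\frac1{2000},\qquad\rho=\frac1{1000},\qquad\mu=\frac1{2000(J+1)}.$$
For $0\le j\le J$ and $|i|\le8\cdot2^J$, draw independent uniform unit vectors $e_{j,i}\in\mathbb R^b$, called *symbols*. If $b\ge CJ$, then with probability at least $0.99$,
$$|\langle e_{j,i},e_{j,i'}\rangle|\le\eta\qquad\text{for all } j \text{ and } i\ne i'.\tag{3}$$
For $z=(z_0,\dots,z_J)\in(\mathbb R^b)^{J+1}$ define
$$p_{j,i}(z_j)=\langle e_{j,i},z_j\rangle-\eta|z_j|-\tfrac1{10},$$
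$$S(z)=\max_\tau\min_{0\le j\le J}\Big(\tau-6\big[2^j-p_{j,\lfloor\tau/2^j\rfloor}(z_j)\big]_0^{2^j}\Big),$$
where $\tau$ ranges over the integers in $[-6\cdot2^J,2^J]$. To display the time $\tau$, the point $z$ must contain one symbol at each dyadic scale, and a missing symbol at scale $2^j$ costs $6\cdot2^j$. The function $S$ is $7$-Lipschitz, with values in $[-6\cdot2^J,2^J]$.

The next function pulls $z$ toward the symbols needed just after time $s$:
$$\gamma_j(s)=100\cdot2^j\sum_i\big[2-|s/2^j-i|\big]_0^1\,e_{j,i},\qquad P(z,s)=\mu\sum_{j=0}^J|z_j-\gamma_j(s)|.$$
The weights in $\gamma_j$ sum to $3$, and $\gamma_j$ is $200$-Lipschitz. Hence $P$ is $\frac1{10}$-Lipschitz in $s$.

**Lemma 5.** Assume (3), and let $s^\circ=S(z^\circ)<2^J$. There is a unit vector $w$ such that, for almost every $z\in B(z^\circ,\rho)$,
$$\partial_wS(z)\ge0,\qquad\partial_wP(z,s)\le-\mu/2\quad\text{whenever }|s-s^\circ|\le7\rho.$$
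Here $\partial_w$ differentiates in $z$ only.

*Proof.* Let $\tau=\lfloor s^\circ\rfloor+1$. Since $S(z^\circ)<\tau$, there is a $j$ with $p_{j,i}(z_j^\circ)<U$, where $U=2^j$ and $i=\lfloor\tau/U\rfloor$. The symbol $e_{j,i}$ has weight $1$ in $\gamma_j(s^\circ)$, so (3) gives $p_{j,i}(\gamma_j(s^\circ))\ge99U$. Therefore $|z_j^\circ-\gamma_j(s^\circ)|\ge97U$.

Let $I$ be the set of values $\lfloor\tau'/U\rfloor$ for admissible $\tau'\in[s^\circ-1,s^\circ+1+6U]$. Then $|I|\le9$. Put
$$\zeta=\gamma_j(s^\circ)+2U\sum_{i'\in I}e_{j,i'}.$$
We have $|\zeta-z_j^\circ|\ge79U$, and for $i'\in I$,
$$p_{j,i'}(\zeta)\ge(2-636\eta-0.1)U\ge1.5U.$$
Let $w$ be the unit vector in block $j$ that points along $\zeta-z_j^\circ$.

The vector $\gamma_j(s)-z_j$ differs from $\zeta-z_j^\circ$ by at most $18U+1401\rho\le20U$. The cosine of the angle between them therefore exceeds $1/2$. This proves the bound for $P$.

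An active branch of $S$ that depends on $z_j$ has the form $\tau'-6(U-p_{j,i'}(z_j))$, with $i'=\lfloor\tau'/U\rfloor$ and $0\le p_{j,i'}(z_j)\le U$. Then $S(z)\le\tau'\le S(z)+6U$, so $i'\in I$. It follows that
$$p_{j,i'}(z_j+\zeta-z_j^\circ)\ge1.5U-2\rho>p_{j,i'}(z_j).$$
Since $p_{j,i'}$ is concave, its derivative along $w$ is positive. ∎

Give $e_{j,i}$ the *label* $(i-2)2^j$. Then $P(z,s)$ involves only symbols with label less than $s$. Call $z$ *$t$-blind* if $\langle e_{j,i},z_j\rangle\le\eta|z_j|$ for every symbol with label at least $t$. If $z$ is independent of those symbols, each of these inequalities fails with probability at most $e^{-\eta^2b/2}$.

**Lemma 6.** Let $t\ge0$ and let $z$ be $t$-blind. On $B(z,\rho)$ we have $S<t+3$, and $S$ is unchanged there if any symbols with label at least $t$ are replaced by zero.

*Proof.* For those symbols, $p_{j,i}<0$ on the ball both before and after replacement. This proves the second claim.

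For $\tau\ge t+3$, choose $j\le J$ with $3\cdot2^j\le\tau-t<6\cdot2^j$. The symbol $e_{j,\lfloor\tau/2^j\rfloor}$ has label greater than $\tau-3\cdot2^j\ge t$. So this $\tau$ contributes at most $\tau-6\cdot2^j<t$ to the maximum. ∎

### Proof of Theorem 3

Take $b=\lceil CJ\rceil$, so that the dimension is $O(J^2)$. Any further coordinates are unused. The function $-S(z)+P(z,S(z))$ is $O(1)$-Lipschitz and has initial gap $O(2^J)$. Let $f$ be its average over balls of radius $\rho$.

Averaging over balls of constant radius makes the gradient $O(\sqrt{\text{dimension}})$-Lipschitz, so $\nabla f$ is $O(J)$-Lipschitz. Under (3), Lemma 5 gives $|\nabla f(z)|\ge\mu/2$ whenever $S(z)<2^J$.

Number the queries $t=0,\dots,T-1$, and treat the output as query $T$, where $3T+3\le2^J$. Answer query $t$ using the function in which all symbols with label at least $3t+3$ are zero. Then query $t$ is independent of the symbols with label at least $3t$. By a union bound, with probability at least $0.99$ every query $t$ is $3t$-blind.

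On this event, Lemma 6 shows that all answers agree with those for $f$, and that the output has $S<2^J$. So $\Omega(2^J)$ queries are necessary to reach gradient norm $\mu/4$. Rescaling the argument and value of $f$ gives the prescribed parameters whenever $N'\ge C2^JJ^3$. ∎

## 4. Adding the locks

Let $n=\lfloor(2^J-3)/12\rfloor$, $t_i=12i$ and $c=\mu/200$. From now on we assume
$$2^J\le N,\qquad b\ge C\ell,\qquad m\le d,\qquad1\le k\le\frac{c^2m}{C\ell}.\tag{4}$$
For $1\le i\le n+1$ and $1\le r\le k$, draw independent vectors $g_{i,r}\sim\mathcal N(0,I_m)$. For $x\in\mathbb R^m$ put
$$y_{i,r}(x)=\sqrt{k/m}\,\langle g_{i,r},x\rangle,\qquad u_i=-\frac1{\sqrt{km}}\sum_rg_{i,r}.$$
By (4) and Gaussian tail bounds, with probability at least $0.99$ we have, for all indices,
$$|g_{i,r}|\le2\sqrt m,\qquad|u_i|\le2,\qquad|y_{j,r}(u_i)+\mathbf 1\{i=j\}|\le c.\tag{5}$$

With $\Lambda=5\sqrt k$, and with an empty maximum equal to zero, define
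$$V_i=\max_ry_{i,r}+c|x|,\qquad\bar V_i=\min\{V_i,10\Lambda\},\qquad M_i=\max_{j\ge i,\ r}|y_{j,r}|,$$
$$B_i=\big[2M_i-3c|x|\big]_0^{10\Lambda},\qquad E_i=\max\big\{B_i,\ [5c|x|]_0^{10\Lambda}\big\}.$$
Under (5), these functions and their branches are $\Lambda$-Lipschitz. Also $V_i\le M_i+c|x|$, which is the average of $2M_i-3c|x|$ and $5c|x|$. Hence
$$\bar V_i\le E_i,\qquad B_{i+1}\le E_i.\tag{6}$$

A nonzero $x$ *opens lock $i$* if $V_i(x)\le0$. By (6), the term $E_i$ pays in advance for the steep part of $V_i$. This lets us switch a lock on without creating a stationary point.

Let $\sigma_i$ be the continuous function that equals $s$ outside $(t_i,t_i+5)$, equals $t_i$ on $[t_i,t_i+4]$, and is affine on $[t_i+4,t_i+5]$. Define
$$G(z,x,s)=\begin{cases}P(z,s)+E_i(x),&s-t_i\in[-3,-2],\\[2pt]\max\big\{P(z,s)+B_{i+1}(x),\ \ P(z,\sigma_i(s))+1+\bar V_i(x)\big\},&s-t_i\in[-1,6],\\[2pt]P(z,s)+B_{i+1}(x),&s-t_i\in[7,8].\end{cases}$$
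On each unit gap between consecutive intervals, interpolate between the two adjacent expressions with weights affine in $s$. For $s\le9$, use $P+E_1$. The hard function is
$$F(z,x)=-2S(z)+30c|x|+G(z,x,S(z)).$$
Adjacent expressions differ by $O(\Lambda)$. So under (5), $F$ is $O(\sqrt k)$-Lipschitz. Since $G\ge0$, we have $F(0)-\inf F=O(2^J)$.

**Lemma 7.** Assume (3) and (5), and let $S(z^\circ)<2^J$. There is a vector of norm at most $3$ along which $F$ has derivative at most $-4c$ almost everywhere in $B((z^\circ,x^\circ),\rho)$.

*Proof.* Let $w$ be given by Lemma 5. On the ball, $S$ takes values in an interval $I$ of length at most $14\rho$. In a direction with $z$-component $w$, the variation of $S$ contributes $(\partial_sG-2)\,\partial_wS$. This is nonpositive when $\partial_sG\le2$.

*Case 1: $I$ meets $[t_i,t_i+5]$.* Then $G$ is given by the middle expression, and $\partial_sG\le1/2$.

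Suppose first that $V_i<10\Lambda$ throughout the ball. Use the direction $(w,u_i)$. At fixed $s$, by (5), the two entries of the maximum have derivatives at most $-\mu/2+8c$ and $\mu-1+3c$. The term $30c|x|$ adds at most $60c$. Since $\mu=200c$, the total is at most $-4c$.

Otherwise, some $x'\in B(x^\circ,\rho)$ has $V_i(x')\ge10\Lambda$. Then $|x'|\ge10$, and $\bar V_i\ge9\Lambda$ on the ball. The two $P$-terms differ by at most $0.4$, so the $x$-term of any active entry is at least $9\Lambda$. An active branch of that term is either constant or a positively homogeneous function $\varphi$. In the latter case,
$$\langle\nabla\varphi(x),x'\rangle\ge\varphi(x)-2\rho\Lambda>0.$$
So $G$ is nonincreasing along $(0,-x'/|x'|)$, while $30c|x|$ has derivative at most $-15c$.

*Case 2: $I$ meets $[t_i+8,t_i+9]$, and $E_{i+1}(x')-B_{i+1}(x')>1$ for some $x'\in B(x^\circ,\rho)$.* The definitions give $5c|x'|>1$ and $M_{i+1}(x')<4c|x'|$. Here $G-P$ is a convex combination of $B_{i+1}$ and $E_{i+1}$. Along $(0,-x'/|x'|)$, each of their branches has derivative at most $8c+3c$. The term $30c|x|$ contributes at most $-15c$, so the total is at most $-4c$.

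*Case 3: neither case holds.* Then $G=P(z,s)+R(x,s)$ on the ball, with $\partial_sR\le1$. On the gap $s-t_i\in[-2,-1]$ this follows from (6). On $[6,7]$, $R$ is nonincreasing in $s$. On $[8,9]$ it holds because Case 2 fails. Hence the derivative of $F$ along $(w,0)$ is at most $-\mu/2$. ∎

## 5. The cost of opening the locks

For $q\in[0,1]$, the *$q$-rationed oracle* returns the function value and, independently with probability $q$, also the gradient. Call an algorithm *diffuse* if each query has a density conditionally on the earlier queries and answers. Such an algorithm almost surely avoids any null set determined by the instance. Put
$$T_1=\frac{c^2km}{100(\log(2k)+qm)},\qquad T_0=\lfloor T_1\rfloor.$$

We first analyze one lock. The case $q=0$ is closely related to [15]; we include a proof of the version we need.

**Lemma 8.** Let $g_1,\dots,g_k$ be independent $\mathcal N(0,I_m)$ vectors. Suppose a query $x\neq0$ reveals the largest and smallest of the numbers $\langle g_r,x\rangle$, their indices, and with probability $q$ the two corresponding vectors. Ties go to the smallest index. Then the probability that one of the first $T_0+1$ queries opens the lock is at most $1/4$.

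*Proof.* Let $\hat x$ be the first opening query among the first $T_0$, or query $T_0+1$ if there is none, normalized to unit length. It is determined by the first $T_0$ answers. Fix the algorithm's random seed and the oracle's coins. If $h$ of these $T_0$ coins reveal vectors, put $D=2T_0+2mh$.

Fix a sequence $I\in\{1,\dots,k\}^{2T_0}$. Consider the experiment that reports the indices in $I$, with the corresponding values and vectors, whether or not they are extremal. It makes at most $D$ adaptive linear measurements, each involving a single $g_r$. Gram–Schmidt turns them into independent standard normals, which we pad with auxiliary normals to form $\xi\in\mathbb R^D$. Given $\xi$, the $g_r$ are independent standard Gaussians on affine subspaces. The center $a_r$ of each is orthogonal to the directions of its subspace, and $\sum_r|a_r|^2\le|\xi|^2$.

The true game has index sequence $I$ exactly when each $g_r$ lies in a certain convex set determined by $(I,\xi)$. Let $w_r$ be the conditional probability of that set, and let $w=\prod_rw_r$. In the true game, the density of $(I,\xi)$ is $w$ times the standard normal density. Therefore
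$$\mathbb E\big[e^{|\xi|^2/4}/w\big]\le k^{2T_0}2^{D/2}.$$

Let $m_r=\mathbb E[g_r\mid I,\xi]$. By (F4), $\sum_r|m_r|^2\le|\xi|^2+2\log(1/w)$. Jensen's inequality then gives
$$\mathbb E\sum_r|m_r|^2\le8T_0\log k+2D\log2.$$
Averaged over the coins, the right side is at most $8T_0(\log(2k)+qm)\le0.08c^2km$.

Given $(I,\xi)$, the $g_r$ are independent. So for $r\ne r'$,
$$\mathbb E\langle m_r,m_{r'}\rangle=\mathbb E\langle g_r,g_{r'}\rangle=0.$$
Let $\bar g=k^{-1/2}\sum_rg_r$. Bounding the conditional variance by (F3), we obtain
$$\mathbb E\langle\bar g,\hat x\rangle^2\le1+\frac1k\,\mathbb E\sum_r|m_r|^2\le1+0.08c^2m.$$
If $\hat x$ opens the lock, then $\langle\bar g,\hat x\rangle\le-c\sqrt m$. Since $c^2m\ge C$, Markov's inequality completes the proof. ∎

**Proposition 9.** Suppose a diffuse algorithm makes at most $nT_1/2$ calls to the $q$-rationed oracle for $F$. With probability at least $0.49$, its output $(z,x)$ satisfies $S(z)<2^J$.

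*Proof.* Let $F_i$ be obtained from $F$ by setting to zero all symbols with label at least $t_i$ and all $g_{j,r}$ with $j>i$.

We claim that $F=F_i$ near $(z,x)$ whenever $V_i(x)>0$ and
$$z\text{ is }t_i\text{-blind},\qquad M_{i+1}(x)<c|x|.\tag{7}$$
By Lemma 6, both functions have the same $S$ near $z$, and $S<t_i+3$. At these times, later locks enter only through the branches $2|y_{j,r}|-3c|x|$. Those branches are negative and are removed by the clipping. For $s\le t_i$, the $P$-terms involve only retained symbols. For $t_i\le s<t_i+3$, both versions of $G$ equal $P(z,t_i)+1+\bar V_i(x)$, because $B_{i+1}=0$ and $P(z,s)-P(z,t_i)<1$. This proves the claim.

Now simulate the oracle with a counter $i$, initially $1$. When a query opens lock $i$, increase the counter by one. Answer each query using $F_i$ for the updated counter. Stop if the counter reaches $n+1$.

Consider the event that a given query arrives with the counter at $i$. This event, and the query itself on this event, do not depend on the vectors omitted from $F_i$. By (4), a union bound shows that with probability at least $0.99$ every query satisfies (7) and the output is $t_i$-blind for the final counter $i$. Indeed, there are $e^{O(\ell)}$ inequalities, and each fails with probability at most $e^{-\eta^2b/2}$ or $2e^{-c^2m/(2k)}$.

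If a query satisfying (7) opens lock $i$, then it satisfies (7) for $i+1$, and
$$V_{i+1}(x)\ge c|x|-M_{i+1}(x)>0.$$
So on the event above, every simulated answer is the true answer.

When the counter becomes $i$, lock $i$ is independent of the past. While the counter stays at $i$, the answers can be computed from the oracle of Lemma 8 and from data independent of that lock. Diffuseness ensures that ties and $x=0$ have probability zero. Thus, with conditional probability at least $3/4$, opening lock $i$ takes more than $T_1$ further queries.

To open all $n$ locks within $nT_1/2$ queries, at least half of them must be opened in at most $T_1$ queries each. By Markov's inequality, this has probability at most $1/2$. Otherwise the final counter satisfies $i\le n$, and Lemma 6 gives $S(z)<t_i+3\le2^J$. ∎

## 6. Hiding the gradients

We now turn $F$ into a function whose ordinary first-order oracle is essentially $q$-rationed. The price is a factor $1/q$ in the Lipschitz constant.

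Let $F$ be defined on $\mathbb R^{d-1}$, and write $\xi=(y,t)\in\mathbb R^{d-1}\times\mathbb R$. Let
$$\psi=(\psi_0,\psi_1,\psi_2):\mathbb R^d\to\mathbb R^{d-1}\times\mathbb R\times\mathbb R$$
have independent coordinates, each of the form
$$\sum_{\omega\in\mathbb Q^d}a_\omega\big(\alpha_\omega\cos\langle\omega,\xi\rangle+\alpha'_\omega\sin\langle\omega,\xi\rangle\big).$$
Here the $\alpha_\omega,\alpha'_\omega$ are independent standard normals and all $a_\omega>0$. Choose $\sum a_\omega(1+|\omega|)$ so small that, with probability at least $0.99$,
$$\|\psi\|_{C^1}\le c\rho/(C\sqrt k).\tag{8}$$
The values and first derivatives of $\psi$ at finitely many distinct points have a nondegenerate Gaussian law. This holds because the Fourier transform of a nonzero, finitely supported distribution cannot vanish on $\mathbb Q^d$.

Fix $q\in(0,1]$. Let $\chi$ be a continuous $1$-periodic function with mean $1$, with $0\le\chi\le2/q$, and with $\chi=0$ on $[q,1]$. For $0<\nu\le1$, define the staircase $\phi_\nu(s)=\int_0^s\chi(r/\nu)\,dr$. It is nondecreasing and satisfies $|\phi_\nu(s)-s|\le\nu$. Put
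$$Y(\xi)=y+\psi_0(\xi),\qquad R(\xi)=F(Y(\xi))+ct+\psi_1(\xi),$$
$$f(\xi)=-ct+\phi_\nu(R(\xi))+\psi_2(\xi).$$

**Lemma 10.** Assume (3), (5) and (8). Then $f$ is $O(\sqrt k/q)$-Lipschitz and $f(0)-\inf f=O(2^J)$. No point $(z,x,t)$ with $S(z)<2^J$ is $(\rho/4,c/10)$-stationary for $f$.

*Proof.* The first two claims follow from $0\le\phi_\nu'\le2/q$ and $|f(y,t)-F(y)|=O(1)$.

Let $v$ be the vector from Lemma 7, and consider the direction $(v,1)$, whose norm is at most $4$. Within distance $\rho/2$ of the point, $R$ changes along this direction at rate at most $-4c+c+O(\sqrt k\,\|\psi\|_{C^1})\le0$. Hence $f$ has derivative at most $-c/2$ almost everywhere there. Every element of $\partial_{\rho/4}f$ at the point therefore has norm at least $c/8$. ∎

**Lemma 11.** Let $\mathcal A$ be a first-order algorithm making $T$ queries. There is a diffuse algorithm $\mathcal A'$ making $T$ calls to the $q$-rationed oracle for $F$ with the following property. As $\nu\to0$, the joint law of $F$ and the output of $\mathcal A$ on $f$ converges in total variation to the joint law of $F$ and the output of $\mathcal A'$.

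*Proof.* We may assume that $\mathcal A$ never repeats a query. At each query $\xi$, record
$$\big(\psi_0(\xi),\ D\psi(\xi),\ U,\ f(\xi)\big),\qquad U=R(\xi)/\nu\bmod1.$$
Given $F$, and provided $F$ is $C^1$ near $Y(\xi)$, the record determines the gradient:
$$\nabla f=-ce_t+\chi(U)\nabla R+\nabla\psi_2.\tag{9}$$

Define an *ideal experiment* as follows. The $U$'s are independent and uniform, the reported value is $-ct+R+\psi_2$, and the reported gradient is (9). That formula involves $\nabla F$ only when $U<q$.

The algorithm $\mathcal A'$ can run the ideal experiment. It draws $\psi$, queries $F$ at $Y(\xi)$, and draws $U$ from $[0,q)$ or $[q,1)$ according to whether it received a gradient. It is diffuse because $\psi_0$ at a new point has a nondegenerate conditional law. In particular, $F$ is almost surely $C^1$ near each of its queries.

Fix $F$ and the seed of $\mathcal A$. First take fixed distinct points $\xi_1,\dots,\xi_T$. Let $p_0,p_1,p_2$ be the joint Gaussian densities of the values and derivatives of $\psi_0,\psi_1,\psi_2$ at these points. Use boldface for vectors indexed by the queries. The true density of the records is
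$$p_0\cdot\nu^T\sum_{\mathbf s\in\nu(\mathbf U+\mathbb Z^T)}p_1\big(\mathbf s-F(\mathbf Y)-c\mathbf t,\ \nabla\boldsymbol\psi_1\big)\;p_2\big(\mathbf f+c\mathbf t-\phi_\nu(\mathbf s),\ \nabla\boldsymbol\psi_2\big).$$
This is a Riemann sum with Gaussian decay. For every value of the records, it converges to
$$p_0\int p_1\big(\mathbf s-F(\mathbf Y)-c\mathbf t,\ \nabla\boldsymbol\psi_1\big)\;p_2\big(\mathbf f+c\mathbf t-\mathbf s,\ \nabla\boldsymbol\psi_2\big)\,d\mathbf s,$$
which is the ideal density.

For adaptive queries, each $\xi_j$ is a function of the earlier records. By successive conditioning, the densities are given by the same formulas evaluated at those points. They still converge pointwise, so Scheffé's lemma gives convergence in total variation. Dominated convergence lets us average over $F$ and the seed. ∎

### Proof of Theorem 2

Let a first-order algorithm make at most $nT_1/2$ queries. Choose $\nu$ so that the distance in Lemma 11 is at most $0.01$. By Proposition 9, with probability at least $0.45$, conditions (3), (5) and (8) hold and the output has $S<2^J$. So there is a fixed $f$ with the properties in Lemma 10 on which the algorithm fails with probability greater than $1/3$.

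For the value oracle, replace $\phi_\nu$ by the identity. Then $f$ is $O(\sqrt k)$-Lipschitz, and a diffuse algorithm simulates its values exactly with the $0$-rationed oracle. The same conclusion holds with $q=0$.

Rescale the argument and value of $f$ so that $(\rho/4,c/10)$ becomes $(\delta,\epsilon)$. For an absolute constant $C_1$, the gap becomes at most $C_1\delta\epsilon2^J/c$. The Lipschitz constant becomes at most $C_1\epsilon\sqrt k/(cq)$ in the first-order case, and at most $C_1\epsilon\sqrt k/c$ in the value case.

Take $J$ maximal with $C_12^J/c\le N$. Then $c=\Omega(1/\ell)$ and $n=\Omega(N/\ell)$. Put
$$b=\lceil C\ell\rceil,\qquad m=d-1-(J+1)b,\qquad\kappa'=\frac{c\kappa}{C_1},\qquad k=\Big\lfloor\min\Big\{\frac{c^2m}{C\ell},\ \kappa'^2\Big\}\Big\rfloor.$$
The hypotheses of the theorem give $m\ge d/2$ and $k\ge1$. Thus (4) holds, and $k=\tilde\Omega(\min\{d,\kappa^2\})$.

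For the value oracle, the rescaled function is $L$-Lipschitz, and
$$Q_0\ge nT_1/2=\tilde\Omega(Nkm)=\tilde\Omega\big(Nd\min\{d,\kappa^2\}\big).$$
For the first-order oracle, take $q=\sqrt k/\kappa'\le1$. The rescaled function is again $L$-Lipschitz, and
$$Q_1\ge nT_1/2=\tilde\Omega\big(N\min\{km,\ \sqrt k\,\kappa'\}\big)=\tilde\Omega\big(N\min\{d^2,\ \sqrt d\,\kappa,\ \kappa^2\}\big).\qquad∎$$
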